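\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{examp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\sHom}{{\mathcal H}om}

\begin{document}

\title[Uniform restriction theorem]{A uniform restriction theorem for parabolic $\lambda$-connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a slope semistable integrable parabolic $\lambda$-connection of rank $r$ stays semistable on a general hypersurface of degree $d\geq r$, for every smooth projective variety and in every characteristic. For surfaces this bound is optimal.
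\end{abstract}

\maketitle

\section{Introduction}

Many questions on semistable sheaves are reduced to curves by the \emph{restriction theorem} of Mehta and Ramanathan \cite{MR82}: slope semistability is inherited by a general hypersurface of large degree. Sheng and Wang \cite[Theorem 3.1]{SW21} extended it to parabolic $\lambda$-connections on the way to their tensor product theorem. Neither result says how large the degree has to be. We show that the rank is always enough.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ over an algebraically closed field $k$ of any characteristic. Let $L$ be a very ample line bundle, $D$ a reduced normal crossing divisor (possibly empty), and $\lambda\in k$. Let $(E_\bullet,\nabla)$ be a $\mu_L$-semistable integrable parabolic $\lambda$-connection of rank $r$ over $(X,D)$. If the positive integer $d$ satisfies
\[
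d\geq r\qquad\text{or}\qquad \binom{d+n-1}{n-1}\geq\Big\lfloor\frac{r^2}{4}\Big\rfloor+2,
\]
then the restriction of $(E_\bullet,\nabla)$ to a general member of $|L^{d}|$ is $\mu_L$-semistable.
\end{thm}

Torsion free sheaves are included, as the case $D=\emptyset$, $\lambda=0$, $\nabla=0$. The bounds do not involve the characteristic, the degree of $X$, the divisor, the weights or the Chern classes. For $n=2$ the condition $d\geq r$ is best possible for every $d$ and in every characteristic (Example \ref{sharp}). For $n\geq 3$ the same example shows that $\binom{d+n-1}{n-1}>r$ is necessary. We do not know whether this is sufficient. Unlike \cite{SW21}, we assume integrability.

In characteristic zero, Flenner \cite{F84} proved the restriction theorem for sheaves under the condition
\[
\frac1d\Big(\binom{d+n}{n}-d-1\Big)>L^n\cdot\max\Big\{\frac{r^2-1}{4},1\Big\}.
\]
On a surface this requires $d$ of size $r^2L^2/2$. In arbitrary characteristic, Maruyama \cite{M80} showed that $d=1$ suffices when $r<n$. For general rank in characteristic $p$ there are the effective theorems of Langer, for sheaves (\cite[Theorem 5.2]{LA04}, \cite[Theorem 2.1]{LA10}) and for Higgs sheaves (\cite[Theorem 10]{LA15}). Their bounds depend on $X$ and on the discriminant. Frobenius pullback multiplies the discriminant by $p^2$, so in general such bounds do not control strong semistability, that is, semistability of all Frobenius pullbacks. Langer \cite[Theorem 3.1]{LA10} obtained a restriction theorem for this notion when $\mu_{\max}(\Omega_X)\leq0$. Applying Theorem \ref{main} to each Frobenius pullback gives the following, again with the optimal bound for surfaces.

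\begin{cor}
Let $X,L,r,d$ be as in Theorem \ref{main}, with $\mathrm{char}\,k=p>0$. A strongly semistable sheaf of rank $r$ on $X$ is strongly semistable on the geometric generic member of $|L^d|$.
\end{cor}

The proof also gives a tensor product theorem in which $d$ takes over the role played by $p$ in the rank condition of \cite{SW21}.

\begin{cor}\label{tensor}
Let $C$ be the generic plane curve of degree $d$ in characteristic $p$, over the field generated over $k$ by the coefficients of its equation. Every semistable bundle of rank at most $d$ on $C$ is strongly semistable. Hence all tensor products of such bundles are semistable.
\end{cor}

We begin as in \cite{F84}, by differentiating the maximal destabilizer on the generic hypersurface with respect to the hypersurface. In characteristic $p$ this is preceded by an inseparable descent, as in \cite{E80} and \cite{LA10}. The derivative is a map $\sK\otimes F\to Q$, where $\sK$ is a syzygy bundle. The usual next step compares the slopes of $\sK$ with the denominator of $\mu(F)-\mu(Q)$. That step loses the factor $r^2L^n$, and in characteristic $p$ also an uncontrolled power of $p$. We replace it by a slope inequality for Kronecker modules (Theorem \ref{ineq}), which is insensitive to finite covers. On surfaces we prove the inequality by degenerating to $d$ hyperplane sections. On each component the negative part of $\sK$ causes a loss of degree. By symmetry, the other components induce parabolic structures at the nodes which repay this loss exactly. Degenerations to reducible hypersurfaces were used for restriction theorems in \cite{MR82} and \cite{BK}.

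\section{Preliminaries on parabolic $\lambda$-connections and Kronecker modules}

We follow \cite{MY92} and \cite[\S2]{SW21}. A parabolic sheaf $E_\bullet$ over $(X,D)$ is a decreasing left continuous family $(E_t)_{t\in\R}$ of torsion free coherent sheaves, with $E_{t+1}=E_t(-D)$ and with finitely many jumps in $[0,1]$. The $E_t$ have a common generic fibre $E_\eta$. A subspace $W\subset E_\eta$ defines a parabolic subsheaf $(E_t\cap W)_t$ and a parabolic quotient. In this way every subquotient of $E_\eta$ has a parabolic degree, and this degree is additive. The parabolic slope is
\begin{equation}\label{parslope}
\mu(E_\bullet)=\int_0^1\mu(E_t)\,dt+\deg D.
\end{equation}
A $\lambda$-connection is a compatible family of maps $\nabla:E_t\to E_t\otimes\Omega_X(\log D)$ satisfying the $\lambda$-Leibniz rule. It is integrable if $[\nabla_\xi,\nabla_\zeta]=\lambda\nabla_{[\xi,\zeta]}$. Semistability is tested on $\nabla$-invariant subspaces of $E_\eta$.

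We use the following standard facts, which are proved as for sheaves (\cite[\S1.3, \S2.3]{HL10}). Harder-Narasimhan (HN) filtrations exist and commute with extension of the ground field. There is no nonzero morphism $F\to Q$ if $\mu_{\min}(F)>\mu_{\max}(Q)$. Semistability is open in flat families.

A \emph{Kronecker module} $M=(F,Q)$ over a field containing $k$ is a linear map $\rho:U\otimes F\to Q$ of finite dimensional vector spaces. We call $U$ the space of arrows. A submodule is a pair of subspaces $(F',Q')$ with $UF'\subset Q'$. Put $u=\dim F$ and $q=\dim Q$. Semistability and HN filtrations are defined by the slope $\sigma(M)=u/(u+q)$, and they commute with field extension. When $u,q>0$, the module is semistable if and only if
\[
\theta(F',Q'):=\frac{\dim F'}{u}-\frac{\dim Q'}{q}\leq 0
\]
for all submodules. By King \cite[Proposition 3.1]{K94}, a semistable $\rho$ satisfies $P(\rho)\neq0$ for some polynomial $P$ over $k$ in the matrix entries such that, for some $m\geq1$,
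\begin{equation}\label{king}
P(B^{-1}\rho A)=(\det A)^{qm}(\det B)^{-um}P(\rho),\qquad A\in GL_u,\ B\in GL_q.
\end{equation}

In the next three lemmata $M$ is semistable and $u,q>0$. A group acting on $M$ acts on $U$, $F$ and $Q$ compatibly with $\rho$, and is allowed to act semilinearly.

\begin{lem}\label{mean}
Let $F^\alpha$ and $Q^\alpha$ be finite decreasing $\R$-filtrations such that every $(F^\alpha,Q^\alpha)$ is a submodule. Then the mean of the jumps of $F$, counted with multiplicity, is at most the mean of the jumps of $Q$.
\end{lem}

\begin{proof}
The difference of the two means is $\int_\R\theta(F^\alpha,Q^\alpha)\,d\alpha$.
\end{proof}

The second lemma is a version of Langton's theorem \cite{L75}.

\begin{lem}\label{langton}
Let $M$ be defined over the fraction field of a discrete valuation ring $\sO\supset k$. Let a finite group act on $\sO$ and $M$, fixing a uniformizer $\tau$ and preserving a lattice $U_\sO\subset U$. Then there are invariant lattices $F_\sO$, $Q_\sO$ with $U_\sO F_\sO\subset Q_\sO$ whose reduction modulo $\tau$ is semistable.
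\end{lem}

\begin{proof}
Invariant lattices with $U_\sO F_\sO\subset Q_\sO$ exist: sum the translates of any lattices and rescale by a power of $\tau$. Fix a basis of $U_\sO$ and take $P$ as above. The valuation of $P(\rho)$, computed in bases of $F_\sO$ and $Q_\sO$, is a nonnegative integer. Choose the lattices so that it is minimal. Suppose the reduction is unstable. Its maximal destabilizer $(F',Q')$ is invariant, so the preimages of $F'$ and $Q'$ form another such pair of lattices. By \eqref{king}, the valuation drops by $muq\,\theta(F',Q')>0$, a contradiction.
\end{proof}

The third lemma is modelled on Simpson's gr-semistable filtration (\cite{S10}, see also \cite[\S3]{SW21}).

\begin{lem}\label{graded}
Let a finite group act on $M$, preserving a subspace $T\subset U$. There are invariant finite decreasing $\Z$-filtrations with
\begin{equation}\label{transv}
TF^a\subset Q^a,\qquad UF^a\subset Q^{a-1},
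\end{equation}
such that $\Gr M=(\bigoplus F_a,\bigoplus Q_a)$, with space of arrows $T\oplus U/T$, is semistable. Here $F_a=F^a/F^{a+1}$ and $Q_a=Q^a/Q^{a+1}$. Moreover $\theta_a:=\theta(F^a,Q^a)\geq0$ for all $a$, and the map $(U/T)\otimes F_a\to Q_{a-1}$ is nonzero whenever $\theta_a>0$.
\end{lem}

\begin{proof}
The trivial filtrations satisfy \eqref{transv}. For any filtrations satisfying \eqref{transv}, the pair $(F^a,Q^{a-1})$ is a submodule. Hence $\theta_a\leq\dim Q_a/q$, and $\sum_a\theta_a\leq1$. This sum lies in $\frac1{uq}\Z$, so we may choose invariant filtrations which maximize it.

Suppose that $\Gr M$ is unstable, with maximal destabilizer $(F',Q')$. This submodule is invariant. It is also graded, because $c\in k^*$ acts on $\Gr M$ by $c^a$ on $F_a$ and $Q_a$ and by $c^{-1}$ on $U/T$. Let $\tilde F^{a+1}\subset F^a$ be the preimage of $F'_a$, and define $\tilde Q^{a+1}$ likewise. These filtrations satisfy \eqref{transv} and increase the sum by $\theta(F',Q')>0$, a contradiction.

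Finally, the part of $\Gr M$ in degrees $<a$ is a submodule, so $\theta_a\geq0$. If the map $(U/T)\otimes F_a\to Q_{a-1}$ vanishes, then the part in degrees $\geq a$ is also a submodule, so $\theta_a\leq0$.
\end{proof}

The last lemma passes from semistable modules to arbitrary ones.

\begin{lem}\label{abel}
Let $M=(F,Q)$ be a Kronecker module with $\rho\neq0$, where $F$ and $Q$ are generic fibres of (parabolic) sheaves. Let $(F^{(i)},Q^{(i)})$, $0\leq i\leq l$, be its increasing HN filtration, with factors $(\bar F_i,\bar Q_i)$. Suppose that $\mu(\bar F_i)\leq\mu(\bar Q_i)$ whenever both spaces are nonzero. Then some nonzero $F/F^{(j)}$ has slope at most that of some nonzero $Q^{(j')}$.
\end{lem}

\begin{proof}
Let $c$ be the largest slope of a nonzero $Q^{(j)}$, and suppose that all nonzero $F/F^{(j)}$ have slope $>c$. Put $f_i=\deg\bar F_i-c\dim\bar F_i$ and $g_i=\deg\bar Q_i-c\dim\bar Q_i$. Let $\sigma_1>\dots>\sigma_l$ be the slopes of the factors as Kronecker modules, and put $\sigma_0=1$, $\sigma_{l+1}=0$. The hypothesis says $(1-\sigma_i)f_i\leq\sigma_ig_i$, and both sides vanish if $\sigma_i\in\{0,1\}$. Summation by parts gives
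\[
\sum_{j=1}^l(\sigma_{j-1}-\sigma_j)\sum_{i\geq j}f_i\ \leq\ \sum_{j=1}^l(\sigma_j-\sigma_{j+1})\sum_{i\leq j}g_i\ \leq\ 0.
\]
All terms on the left are nonnegative. Since $\rho\neq0$, we have $0<\sigma_j<1$ for some $j$. The $j$-th term on the left is then positive, a contradiction.
\end{proof}

\section{Slope inequality}

Fix $d\geq1$, and put
\[
V_j=H^0(\PP^n,\sO(j)),\qquad V=V_d,\qquad N=\dim V-1,
\]
\[
b=\dim V-\dim V_{d-1}=\binom{d+n-1}{n-1}.
\]
We call $r$ \emph{admissible} if $n=2$ and $r\leq d$, or if $\lfloor r^2/4\rfloor\leq b-2$. Let $\sK_\PP$ be the kernel of $V\otimes\sO_{\PP^n}\to\sO_{\PP^n}(d)$.

Let $\pi:X\to\PP^n$ be a finite morphism, possibly inseparable. Put $H=\pi^*\sO(1)$ and $\sK=\pi^*\sK_\PP$. The total space of $\sK$ is the incidence variety
\[
Z=\{(x,f)\in X\times V\ |\ f(\pi(x))=0\}.
\]
We denote pullbacks of $\sK$ by the same letter, so that $T_{Z/X}=\sK$. Let $Y$ be the generic fibre of $Z\to V$. It is projective over $\kappa=k(V)$. Being a localization of $Z$, it is regular and integral, but it need not be smooth over $\kappa$. Degrees on $Y$ are taken with respect to $H$.

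From now on we fix $\pi_0$ such that the corresponding $Y_0$ is smooth over $\kappa$. In characteristic $p$, let $\pi_e$ be $\pi_0$ followed by $(x_i)\mapsto(x_i^{p^e})$, and let $\sK_e,Z_e,Y_e$ be the associated objects. Then $Z_{e+1}$ is the base change of $Z_e$ by the absolute Frobenius of $X$. The relative Frobenius over $X$ and the projection induce finite flat maps
\[
\varphi:Y_e\to Y_{e+1},\qquad \psi:Y_{e+1}\to Y_e.
\]
The composite $\psi\varphi$ is the absolute Frobenius $\Fr$, and $\psi^*\sK_e=\sK_{e+1}$. Pullback by either map multiplies all degrees by a positive constant. If $K=k(X)$ and $z_1,\dots,z_N$ are linear coordinates on the generic fibre of $Z_0\to X$, then the function field of $Y_e$ is
\[
K_e=K(z_1^{p^e},\dots,z_N^{p^e}).
\]
In characteristic zero we only allow $e=0$. The main result of this section is the following.

\begin{thm}\label{ineq}
Let $F,Q$ be torsion free sheaves on $Y_e$ of ranks $u,q>0$, with $u+q$ admissible. Let $\rho:\sK_e\otimes F\to Q$ be a morphism whose generic fibre is a semistable Kronecker module. Then $\mu(F)\leq\mu(Q)$.
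\end{thm}

For an arbitrary $\rho$, the HN factors of the generic fibre define torsion free subquotients of $F$ and $Q$ to which the theorem applies. Lemma \ref{abel} then gives the next statement. It uses the theorem only in total rank at most $u+q$.

\begin{cor}\label{vanish}
Let $F,Q$ be torsion free sheaves on $Y_e$ of ranks $u,q$, with $u+q$ admissible. If $\mu_{\min}(F)>\mu_{\max}(Q)$, then every morphism $\sK_e\otimes F\to Q$ is zero.
\end{cor}

We need two lemmata. We drop the index $e$ whenever it stays fixed. The first half of the next proof is the argument of Green's vanishing theorem \cite[Theorem 3.a.1]{G84}.

\begin{lem}\label{linear}
A torsion free quotient of $\sK|_Y$ of rank $l\leq b-2$ has nonnegative degree.
\end{lem}

\begin{proof}
Let $B=\{f=0\}\subset\PP^n$ be a general hypersurface of degree $d$. We first show that
\begin{equation}\label{green}
H^0\big(B,\textstyle\bigwedge^l\sK_\PP^\vee\otimes\sO(a)\big)=0\qquad\text{for }a<0.
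\end{equation}
It suffices to treat $a=-1$. Contraction with the evaluation map is a surjection $\bigwedge^{l+1}V\otimes\sO\to\bigwedge^l\sK_\PP\otimes\sO(d)$. So a nonzero section gives a nonzero linear map
\[
\alpha:\textstyle\bigwedge^{l+1}V\to H^0(B,\sO(d-1))=V_{d-1},
\]
such that $\alpha(g_0\wedge\dots\wedge g_l)$ vanishes at the common zeros of the $g_i$ on $B$. Choose general points $y_1,\dots,y_N\in B$ and a basis $f,f_1,\dots,f_N$ of $V$ with $f_i(y_j)=0$ for $i\neq j$. Any $l+1$ basis elements have at least $N-l-1\geq\dim V_{d-1}$ common zeros among the $y_j$. As the points are general, $\alpha=0$. This proves \eqref{green}.

Now suppose that a quotient of rank $l$ has negative degree. Since $Z$ is a vector bundle over $X$ and $Y$ is a localization of $Z$, its determinant is the restriction of a line bundle $A$ on $X$, and $A\cdot H^{n-1}<0$. The sheaf $\sA=\pi_*A$ is locally free. By the projection formula, $\bigwedge^l\sK_\PP^\vee\otimes\sA$ has a nonzero section on the generic hypersurface of degree $d$. By semicontinuity it has one on every hypersurface of degree $d$, over every extension of $k$.

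The preimage in $X$ of the generic line of $\PP^n$ is an integral curve, being a localization of a projective bundle over $X$. On this curve $A$ has negative degree, hence no sections. So for a general line $\ell$ we have $\sA|_\ell=\bigoplus\sO(a_i)$ with all $a_i<0$. Take coordinates with $\ell=\{x_2=\dots=x_n=0\}$. Put $B^\circ=B\setminus\{x_0=x_1=0\}$ and consider
\[
\gamma:B^\circ\times\A^1\to\PP^n,\qquad (x,s)\mapsto(x_0:x_1:sx_2:\dots:sx_n).
\]
Over $k(s)$ this is the restriction of a projective transformation, and $\sK_\PP$ is homogeneous. Therefore $\bigwedge^l\sK_\PP^\vee|_{B^\circ}\otimes\gamma^*\sA$ has a nonzero section over $k(s)$. After multiplication by a suitable power of $s$, this section is regular and not identically zero along $s=0$. There it gives a nonzero section of $\bigoplus_i\bigwedge^l\sK_\PP^\vee\otimes\sO(a_i)$ on $B^\circ$. It extends to $B$, because $B\setminus B^\circ$ is empty or of codimension two. This contradicts \eqref{green}.
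\end{proof}

For the second lemma, let $\Gamma$ be a regular integral projective curve over a field. Let $(x_j)_{j\in J}$ be finitely many distinct closed points of the same degree $\nu$. A \emph{flagged bundle of length $m$} is a vector bundle $G$ with $m$ subspaces $G_j^1,\dots,G_j^m$ in each fibre $G(x_j)$. Morphisms are required to respect these subspaces. Subbundles and quotient bundles carry the intersections and the images. For a nonempty $I\subset J$ with $|I|\geq m$, set
\[
\deg_IG=\deg G+\frac{\nu}{|I|}\sum_{j\in I}\sum_{a=1}^m\dim G_j^a,\qquad \mu_I(G)=\frac{\deg_IG}{\mathrm{rk}\,G}.
\]
This degree is additive. Let $\phi:G\to G'$ be a morphism which is generically bijective. Its cokernel has length at least $\dim\ker\phi(x_j)$ at $x_j$, while $\dim G_j^a-\dim G_j'^a\leq\dim\ker\phi(x_j)$. Since $m\leq|I|$, we get $\deg_IG\leq\deg_IG'$. The usual arguments now give a unique HN filtration for $\mu_I$. We index it by slopes and write it as $G_I^{\geq\alpha}$. Every morphism respects these filtrations, and for this it only has to respect the subspaces at the points $x_j$ with $j\in I$.

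We call $G$ \emph{symmetric} if the symmetric group $\fS(J)$ acts on $\Gamma$ and on $G$, possibly semilinearly over the ground field, permuting the points $x_j$ and their subspaces accordingly. The induction in the next proof imitates the one in Maruyama's restriction theorem \cite{M80}.

\begin{lem}\label{symmetric}
Let $G$ be a symmetric flagged bundle of rank $c$ and length $m\geq1$, and let $m+c-1\leq s\leq|J|$. Then the filtration $G_I^{\geq\alpha}$ is the same for all $I\subset J$ with $|I|=s$.
\end{lem}

\begin{proof}
Any two such subsets are connected by exchanging one element at a time, so we may assume $|J|=s+1$. We use induction on $c$. By symmetry, the number $\mu_I(G)$ does not depend on $I$. If $G$ is semistable for one of the sets $J\setminus\{i\}$, then it is semistable for all of them, and we are done. This covers the case $c=1$.

Note also that $\deg_J$ is the average of the functions $\deg_{J\setminus\{i\}}$. Hence, whenever the lemma holds, the common filtration is $G_J^{\geq\alpha}$.

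Suppose that $G$ is unstable for $J'=J\setminus\{i\}$. Its HN factors are symmetric with respect to $\fS(J')$ and have rank at most $c-1$. Apply the induction hypothesis and the preceding remark to them, with $J'$ and $s-1$ in place of $J$ and $s$. It follows that they are semistable, with unchanged slopes, for each set $J\setminus\{i,j\}$. Therefore
\[
G^{\geq\alpha}_{J\setminus\{i\}}=G^{\geq\alpha}_{J\setminus\{i,j\}}.
\]
The right hand side is symmetric in $i$ and $j$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
Put $r=u+q$. Steps 1 and 2 treat the cases which follow from Lemma \ref{linear}. Steps 3 to 5 treat the remaining case on surfaces.

\smallskip
{\itshape Step 1.} Suppose that $u=1$ or $q=1$. Semistability says that $\sK\to\sHom(F,Q)$ is generically surjective. The target has rank $r-1$, and $r-1\leq b-2$ under either admissibility condition. By Lemma \ref{linear} its degree is nonnegative, which is the assertion.

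\smallskip
{\itshape Step 2.} Suppose that $\lfloor r^2/4\rfloor\leq b-2$. We first arrange that $\sHom(F',Q')$ is semistable for all HN factors $F'$ of the sheaf $F$ and $Q'$ of the sheaf $Q$. In characteristic zero this is automatic \cite[Theorem 3.1.4]{HL10}.

In characteristic $p$ we use induction on $r$, for all $e$ at once. Let $G$ be a semistable sheaf of rank $<r$ on some $Y_{i+1}$. Then $\varphi^*G$ carries the canonical connection along $T_{Z_i/X}=\sK_i$. The second fundamental form of its maximal destabilizer vanishes, by Corollary \ref{vanish} in rank $<r$. By Cartier descent the maximal destabilizer comes from $G$. Hence $\varphi^*G$ is semistable.

Let $\Phi_e:Y_0\to Y_e$ be the composite of the maps $\varphi$. For $m\gg0$, the HN factors of
\[
\Fr^{m*}\Phi_e^*F=\Phi_{e+m}^*\psi^{m*}F
\]
on the smooth variety $Y_0$ are strongly semistable \cite[Theorem 2.7]{LA04}, and likewise for $Q$. We may replace $\rho$ by $\psi^{m*}\rho$, and so assume $m=0$. By the previous paragraph, $\Phi_e^*$ preserves the HN filtrations of $F$ and $Q$. Thus $\Phi_e^*F'$ and $\Phi_e^*Q'$ are strongly semistable. Tensor products of strongly semistable sheaves are semistable modulo torsion \cite[Theorem 3.23]{RR84}. So $\sHom(F',Q')$ is semistable after pullback to $Y_0$, and hence on $Y_e$.

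Now let $F^{\geq\alpha}$ and $Q^{\geq\alpha}$ be the HN filtrations, indexed by slopes. Every nonzero subsheaf of $\sHom(F^{\geq\alpha},Q/Q^{\geq\alpha})$ has negative degree and rank at most $uq\leq b-2$. By Lemma \ref{linear}, the image of $\sK$ in this sheaf is zero. So every $(F^{\geq\alpha},Q^{\geq\alpha})$ is a submodule, and Lemma \ref{mean} gives $\mu(F)\leq\mu(Q)$.

\smallskip
{\itshape Step 3.} It remains to treat the case $n=2$ and $2\leq u,q\leq d-2$. Let $h_1,\dots,h_d\in V_1$ and $g\in V$ have independent indeterminates as coefficients, and let $k_0$ be the field these generate over $k$. Over the ring $\sO=k_0[\tau]_{(\tau)}$ consider the flat family of curves
\[
\sC=\{h_1\cdots h_d+\tau g=0\}\subset X_\sO.
\]
Its generic fibre is obtained from $Y$ by a purely transcendental extension of $\kappa$. The group $\fS_d$ acts on $\sC$ by permuting the $h_i$. It fixes the equation, so the pullbacks of $F$, $Q$ and $\rho$ to the generic fibre are equivariant.

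The special fibre is $\sum\Gamma_i$, where $\Gamma_i=\{h_i=0\}\subset X_{k_0}$. The schemes $\Gamma_i$ and $\Gamma_i\cap\Gamma_j$ are localizations of vector bundles over $X$. So they are regular and integral, even when $\pi$ is inseparable. In particular $\Gamma_i\cap\Gamma_j$ is one reduced closed point, of degree $\nu=H^2$ over $k_0$. Neither $g$ nor a third form $h_l$ vanishes at this point, and near it the equation can be solved for $\tau$. At all other points the special fibre is regular. Hence $\sC$ is a regular scheme of dimension two.

Put $\Gamma=\Gamma_1$, $J=\{2,\dots,d\}$ and $x_j=\Gamma\cap\Gamma_j$. Apply Lemma \ref{langton} at the generic point of $\Gamma$, with the group $\fS(J)$, and transport the lattices to the other $\Gamma_i$ by $\fS_d$. They define equivariant reflexive extensions of $F$ and $Q$ to $\sC$. These are locally free, and we denote them by the same letters. The map $\rho$ extends to $\sC$, because it extends in codimension one. It is semistable at the generic point of $\Gamma$. By flatness and symmetry, the degrees of $F$ and $Q$ on $Y$ are $d$ times their degrees on $\Gamma$. So we have to show that
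\begin{equation}\label{goal}
\mu(F|_\Gamma)\leq\mu(Q|_\Gamma).
\end{equation}

\smallskip
{\itshape Step 4.} Let $T_i\subset V\otimes k_0$ be the space of multiples of $h_i$. It spans a trivial subbundle of $\sK|_{\Gamma_i}$. The kernel of the evaluation map of $\sO_{\PP^1}(d)$ is $\sO_{\PP^1}(-1)^{\oplus d}$, so there is an exact sequence
\[
0\to T_1\otimes\sO_\Gamma\to\sK|_\Gamma\to R\otimes H^{-1}\to0,
\]
where $R$ is a $k_0$-vector space. The forms $h_1$ and $h_j$ generate the ideal of a point of the plane, so
\begin{equation}\label{node}
\sK(x_j)=(T_1+T_j)\otimes k_0(x_j).
\end{equation}

Apply Lemma \ref{graded} at the generic point of $\Gamma$, with the subspace spanned by $T_1$ and the group $\fS(J)$. We obtain filtrations of $F|_\Gamma$ and $Q|_\Gamma$ by subbundles $F^a$ and $Q^a$, with graded pieces $F_a$ and $Q_a$. Put
\[
S=\{a\ |\ \theta_a>0\},\qquad F^\sharp=\bigoplus_aF_a\otimes H^{-a},\qquad Q^\sharp=\bigoplus_aQ_a\otimes H^{-a}.
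\]
Because of the twists, the elements of both $T_1$ and $R$ act as morphisms $F^\sharp\to Q^\sharp$. The generic fibre of $(T_1\oplus R)\otimes F^\sharp\to Q^\sharp$ is the semistable module $\Gr M$. Summation by parts gives
\begin{equation}\label{loss}
\mu(F^\sharp)-\mu(Q^\sharp)=\mu(F|_\Gamma)-\mu(Q|_\Gamma)-\nu\sum_{a\in S}\theta_a.
\end{equation}

Transport the filtrations to $\Gamma_j$ by any permutation sending $1$ to $j$. Let $F^{a,j}\subset F(x_j)$ and $Q^{a,j}\subset Q(x_j)$ be the fibres of the transported subbundles. Then $T_jF^{a,j}\subset Q^{a,j}$. Now take the associated graded of $F^{a,j}$ with respect to the filtration $F^\bullet(x_j)$ coming from $\Gamma$, and twist it. This gives a graded subspace of $F^\sharp(x_j)$ of dimension $\mathrm{rk}\,F^a$. Doing so for $a\in S$ and $j\in J$ makes $F^\sharp$, and each of its summands, a symmetric flagged bundle of length $|S|$. The same construction applies to $Q^\sharp$. The subspaces contribute exactly $\nu\sum_{a\in S}\theta_a$ to the difference of slopes. So by \eqref{loss}, for every nonempty $I\subset J$ with $|I|\geq|S|$,
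\begin{equation}\label{repay}
\mu_I(F^\sharp)-\mu_I(Q^\sharp)=\mu(F|_\Gamma)-\mu(Q|_\Gamma).
\end{equation}

An element of $T_1\cap T_j$ respects both filtrations at $x_j$, hence it respects the new subspaces at $x_j$. By \eqref{node}, every element of the fibre $(R\otimes H^{-1})(x_j)$ lifts to $T_j\otimes k_0(x_j)$. Such a lift maps $F^{a,j}\cap F^{a'}(x_j)$ into $Q^{a,j}\cap Q^{a'-1}(x_j)$. Hence $R$ respects the new subspaces at all the points $x_j$. It follows that the HN filtrations for $\mu_I$ are respected by $R$, and also by
\[
T_I=h_1\Big(\prod_{j\in I}h_j\Big)V_{d-1-|I|}\otimes k_0\ \subset\ T_1.
\]

\smallskip
{\itshape Step 5.} By Lemma \ref{graded}, the map $R\otimes F_a\otimes H^{-1}\to Q_{a-1}$ is nonzero for $a\in S$. In particular $|S|\leq\min(u,q)\leq d-2$.

Suppose first that $|S|=d-2$. Then $u=q=|S|$. The bundles $F_a$ and $Q_{a-1}$ with $a\in S$ have rank one, and there are no other graded pieces. So the module $R\otimes F^\sharp\to Q^\sharp$ is already generically semistable. Lemma \ref{mean}, applied to the HN filtrations for $I=J$, and \eqref{repay} give \eqref{goal}.

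Now suppose that $|S|\leq d-3$. We claim that the HN filtrations of $F^\sharp$ and $Q^\sharp$ are the same for all $I$ with $|I|=d-3$. This can be checked on each summand.

Let $m$ be the number of $a\in S$ with $F^a\neq F|_\Gamma$. An index $a\in S$ with $F^a=F|_\Gamma$ adds the same constant to all slopes on $F^\sharp$, so we may omit it. There are at least $m+1$ nonzero pieces $F_a$. Indeed, the $m$ subbundles just counted are nonzero, proper and pairwise distinct, because $F_a\neq0$ for $a\in S$. Hence each summand of $F^\sharp$ has rank $c\leq u-m$, and
\[
m+c-1\leq u-1\leq d-3.
\]
If $m=0$ there is nothing to prove, and otherwise Lemma \ref{symmetric} applies. For $Q^\sharp$ we count the $a\in S$ with $Q^a\neq0$, and argue in the same way using $Q_{a-1}\neq0$. This proves the claim.

The common filtrations are respected by $R$ and by all $T_I$ with $|I|=d-3$. For $I=J\setminus\{i,i'\}$, the product $\prod_{j\in I}h_j$ vanishes at all the nodes of the plane curve $h_2\cdots h_d=0$ except the node $h_i=h_{i'}=0$. So these $\binom{d-1}{2}$ products are linearly independent, and they form a basis of $V_{d-3}\otimes k_0$. Consequently the spaces $T_I$ span $T_1$. Thus the common filtrations consist of submodules for the whole space $T_1\oplus R$. Lemma \ref{mean} and \eqref{repay} give \eqref{goal}.
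\end{proof}

\section{Restriction theorem}

We return to the setting of Theorem \ref{main}. Two more lemmata are needed. The first provides the map $\pi_0$.

\begin{lem}\label{projection}
Let $\pi_0:X\to\PP^n$ be given by $n+1$ general sections of $L$. Then $\pi_0$ is finite, and $Y_0$ is smooth over $\kappa$ and transversal to all strata of $D$.
\end{lem}

\begin{proof}
Finiteness is clear. Let $W$ be $X$ or a stratum of $D$, of dimension $w$. For $x\in W$, the sections of $L$ have arbitrary $1$-jets along $W$ at $x$. Linear maps $k^w\to k^n$ of rank at most $w-c$ have codimension $c(n-w+c)\geq c$. So for general $\pi_0$, the locus where $d(\pi_0|_W)$ has rank $i$ has dimension at most $i$. At a point of this locus, the vanishing of the $1$-jet of $\pi_0^*f|_W$ imposes $i+1$ conditions on $f\in V$. Hence this happens nowhere for generic $f$.
\end{proof}

Since $Y_0$ is a localization of $Z_0$, which is smooth over $X$, the sheaves $E_t|_{Y_0}$ are torsion free. Let $\tilde\nabla$ be the pullback of $\nabla$ to $Z_0$. It lets all logarithmic vector fields of $Z_0$ act on $E_\bullet|_{Y_0}$. The restriction $\nabla|_{Y_0}$ is the action of the first term of the exact sequence
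\[
0\to T_{Y_0/\kappa}(-\log D)\to T_{Z_0}(-\log D)|_{Y_0}\to V\otimes\sO_{Y_0}\to0.
\]
The next lemma is the only place where integrability is used. For Higgs sheaves, compare \cite[Lemma 3.7]{S92} and \cite[Theorem 10]{LA15}.

\begin{lem}\label{invariant}
The maximal destabilizer $F_\bullet$ of $(E_\bullet,\nabla)|_{Y_0}$ is $\tilde\nabla$-invariant.
\end{lem}

\begin{proof}
Let $Q_\bullet$ be the quotient. For $v\in V$, choose local lifts $\tilde v$ of the constant vector field $v$. The maps $F_t\to Q_t$ induced by $\tilde\nabla_{\tilde v}$ are $\sO_{Y_0}$-linear and do not depend on the lift. So they define a parabolic morphism $\beta_v:F_\bullet\to Q_\bullet$. If $\xi$ is tangent to $Y_0/\kappa$, then so is $[\xi,\tilde v]$. Hence $[\tilde\nabla_\xi,\tilde\nabla_{\tilde v}]=\lambda\tilde\nabla_{[\xi,\tilde v]}$ preserves $F_\bullet$. This means that $\beta_v$ is a morphism of parabolic $\lambda$-connections. Since $\mu_{\min}(F_\bullet)>\mu_{\max}(Q_\bullet)$, it is zero.
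\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $r\geq2$. If $n\geq3$ and $d\geq r$, then $b\geq\binom{r+2}{2}\geq\lfloor r^2/4\rfloor+2$. So $r$ is admissible in all cases.

\smallskip
{\itshape Step 1.} Choose $\pi_0$ as in Lemma \ref{projection}. Then $Y_0$ is a member of $|L^d|$ defined over $\kappa$. Semistability is open and is insensitive to field extension, so it suffices to show that $(E_\bullet,\nabla)|_{Y_0}$ is semistable. Suppose it is not. Let $F_\bullet$ be its maximal destabilizer and $Q_\bullet$ the quotient. As parabolic $\lambda$-connections they satisfy
\begin{equation}\label{gap}
\mu_{\min}(F_\bullet)>\mu_{\max}(Q_\bullet).
\end{equation}
The generic fibre $F_\eta\subset E_\eta\otimes_KK_0$ is not defined over $K$. Otherwise it would come from a subspace of $E_\eta$, which is $\nabla$-invariant by Lemma \ref{invariant}. That subspace would destabilize $E_\bullet$, since restriction to $Y_0$ multiplies parabolic degrees by $d$.

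\smallskip
{\itshape Step 2.} In characteristic zero put $e=0$. In characteristic $p$ we have $\bigcap_eK_e=K$, so there is a largest $e$ such that $F_\eta$ is defined over $K_e$. Write $F_\eta=F'\otimes_{K_e}K_0$ and $Q'=(E_\eta\otimes K_e)/F'$. Let $\partial_1,\dots,\partial_N$ be the partial derivatives of $K_e$ over $K$ with respect to its generators $z_i^{p^e}$ (or $z_i$ in characteristic zero). They act on $E_\eta\otimes K_e$ through the second factor. By the choice of $e$, they do not all preserve $F'$.

We have $\tilde\nabla_{\partial/\partial z_i}=\lambda(1\otimes\partial/\partial z_i)$, and this operator preserves $F_\eta$. Therefore
\begin{equation}\label{dichotomy}
\lambda=0\qquad\text{or}\qquad e\geq1.
\end{equation}

For each $t$, let $F'_t$ and $Q'_t$ be the subsheaf and the quotient of $E_t|_{Y_e}$ defined by $F'$. Since $E_t|_{Y_e}$ is pulled back from $X$, it has a canonical connection along $T_{Z_e/X}=\sK_e$. The second fundamental forms are morphisms
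\[
\rho_t:\sK_e\otimes F'_t\to Q'_t.
\]
They have a common generic fibre $M=(F',Q')$. This is a Kronecker module over $K_e$ with $\rho\neq0$, whose arrows are induced by the $\partial_i$.

\smallskip
{\itshape Step 3.} Let $M^{(j)}=(F^{(j)},Q^{(j)})$ be a step of the HN filtration of the Kronecker module $M$. We claim that $F^{(j)}\otimes K_0$ and $Q^{(j)}\otimes K_0$ are $\tilde\nabla$-invariant.

For a derivation $\xi$ of $K$ over $k$, let $\tilde\xi$ be its extension to $K_0$ which kills the $z_i$. The operator $\tilde\nabla_{\tilde\xi}$ preserves $E_\eta\otimes K_e$ and commutes there with the $\partial_i$. By Lemma \ref{invariant} it preserves $F'$. So it acts on $F'$ and $Q'$, commuting with the arrows $\partial_i$. The induced map $M^{(j)}\to M/M^{(j)}$ is $K_e$-linear, so it is a morphism of Kronecker modules. It vanishes, because $M^{(j)}$ is a step of the HN filtration.

The operators $\tilde\nabla_{\partial/\partial z_i}$ also preserve $F^{(j)}\otimes K_0$ and $Q^{(j)}\otimes K_0$, by \eqref{dichotomy}. The $\tilde\xi$ and the $\partial/\partial z_i$ span the derivations of $K_0$ over $k$, so the claim follows. In particular these subspaces define parabolic $\lambda$-subconnections of $F_\bullet$ and $Q_\bullet$.

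\smallskip
{\itshape Step 4.} Let $(\bar F,\bar Q)$ be an HN factor of $M$ with both spaces nonzero. For each $t$ it defines torsion free subquotients $\bar F_t$ of $F'_t$ and $\bar Q_t$ of $Q'_t$. The map $\rho_t$ induces a generically semistable morphism $\sK_e\otimes\bar F_t\to\bar Q_t$. By Theorem \ref{ineq}, $\mu(\bar F_t)\leq\mu(\bar Q_t)$. Pull back by the finite flat map $Y_0\to Y_e$ and integrate over $t$. By \eqref{parslope} we get $\mu(\bar F_\bullet)\leq\mu(\bar Q_\bullet)$ on $Y_0$.

Lemma \ref{abel} now gives a nonzero quotient of $F_\bullet$ whose slope is at most that of a nonzero subsheaf of $Q_\bullet$. By Step 3, both are compatible with the $\lambda$-connections. This contradicts \eqref{gap}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tensor}]
Take $X=\PP^2$ and $\pi_0=\mathrm{id}$, so that $C=Y_0$. Let $G$ be semistable of rank at most $d$. Suppose that $\Fr^*G$ is unstable, with maximal destabilizer $F$ and quotient $Q$. By Cartier descent over the perfect field $k$, the canonical connection induces a nonzero map $T_{Z_0}|_C\otimes F\to Q$. It vanishes on $\sK\otimes F$ by Corollary \ref{vanish}, so it factors through $T_{\PP^2}|_C\otimes F$. But $T_{\PP^2}$ is globally generated and $\mathrm{Hom}(F,Q)=0$, a contradiction. Hence $\Fr^*G$ is semistable, and we may iterate. The last assertion follows from \cite[Theorem 3.23]{RR84}.
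\end{proof}

\begin{examp}\label{sharp}
Let $\Lambda\subset\PP^n$ be a hyperplane, and put
\[
G=\ker\big(H^0(\Lambda,\sO_\Lambda(d))\otimes\sO_{\PP^n}\to\sO_\Lambda(d)\big).
\]
This is a vector bundle of rank $b=\binom{d+n-1}{n-1}$ and degree $-1$, with $H^0(G)=0$. A nonzero reflexive subsheaf of a trivial bundle has degree at most zero, and it is trivial if its degree is zero. Therefore every nonzero subsheaf of $G$ has degree at most $-1$, and $G$ is stable.

If $Y=\{f=0\}$ has degree $d$ and does not contain $\Lambda$, then $f|_\Lambda$ is a nonzero section of $G|_Y$. So $G|_Y$ is unstable. For $n=2$ the rank of $G$ is $d+1$. Hence the condition $d\geq r$ of Theorem \ref{main} cannot be weakened for surfaces, for any $d$ and in any characteristic.
\end{examp}

\end{document}
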